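\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}^1}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fav}{Fav}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
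\numberwithin{equation}{section}

\title{Favard length and Lipschitz graphs: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Favard length, Besicovitch projection theorem, big pieces of Lipschitz graphs, maximal function}

\begin{document}

\begin{abstract}
D\k{a}browski showed that if the Favard length of an Ahlfors regular planar set is comparable to its length, then a definite proportion of the set lies on one Lipschitz graph. We give a short proof whose only analytic tool is the weak type inequality for the Hardy--Littlewood maximal operator. It also improves the bounds, and it extends to every dimension and codimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a unit vector $\theta\in\bS$ put $\pi_\theta(x)=x\cdot\theta$, and let $\sigma$ be the uniform probability measure on $\bS$. The \emph{Favard length} of a compact set $E\subset\R^2$ is
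\[
\Fav(E)=\int_{\bS}\HH(\pi_\theta(E))\,d\sigma(\theta).
\]
Besicovitch \cite{Bes} proved that a set of finite length with $\Fav(E)>0$ meets some Lipschitz graph in positive length. (Graphs may be taken over any line.) D\k{a}browski \cite{Dab24} made this quantitative for the following class of sets.

\begin{definition*}
A compact set $E\subset\R^2$ is \emph{Ahlfors regular with constant $A\ge1$} if $r/A\le\HH(E\cap B(x,r))\le Ar$ whenever $x\in E$ and $0<r<\diam(E)$.
\end{definition*}

The purpose of this paper is to give a short proof of his theorem, in a sharper form.

\begin{theorem}\label{thm:main}
Let $E\subset\R^2$ be Ahlfors regular with constant $A$, and let $\Fav(E)\ge\kappa\HH(E)$, where $0<\kappa<1$. Then some Lipschitz graph $\Gamma$ satisfies $\lip(\Gamma)\le CA/\kappa$ and
\begin{equation}\label{eq:size}
\HH(E\cap\Gamma)\ge\exp\bigl(-\exp\bigl(CA^2\kappa^{-2}\log(2A/\kappa)\bigr)\bigr)\,\HH(E).
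\end{equation}
The constant $C$ is absolute.
\end{theorem}

\begin{remark}
In \cite{Dab24} the Lipschitz constant is doubly exponential in $A^5\kappa^{-3}\log(A/\kappa)$, and the lower bound for $\HH(E\cap\Gamma)$ is triply exponential in the same quantity. We have no reason to think that \eqref{eq:size} is sharp.
\end{remark}

\begin{remark}
Boundedness of $E$ is implicit in \cite{Dab24}, where $\diam(E)$ is normalized to $1$. We use upper regularity only to know that $\HH(E)<\infty$. No result of \cite{Dab24} or of its predecessors is assumed, and neither is Besicovitch's theorem.
\end{remark}

\subsection{Quantitative rectifiability}
Only one lemma of the proof makes real use of the plane. In Appendix~\ref{app:high} we prove that lemma for the Grassmannian $\bG$ of $m$-planes in $\R^d$, where $0<m<d$. In this setting $\sigma$ is the invariant probability measure on $\bG$, and $\pi_\theta$ is the orthogonal projection onto $\theta\in\bG$. The outcome is a quantitative version of Federer's projection theorem \cite{Fed}. Such an extension was suggested in \cite[Remark 1.4]{Dab24}, and we have not found it in the literature.

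\begin{theorem}\label{thm:high}
Let $A\ge1$ and $0<\kappa<1$. Let $E\subset\R^d$ be compact, with $0<\Hm(E)<\infty$ and $\Hm(E\cap B(x,r))\ge r^m/A$ for $x\in E$ and $0<r<\diam(E)$. If
\[
\int_{\bG}\Hm(\pi_\theta(E))\,d\sigma(\theta)\ge\kappa\Hm(E),
\]
then the conclusion of Theorem~\ref{thm:main} holds with an $m$-dimensional Lipschitz graph $\Gamma$, with $\Hm$ in place of $\HH$, and with $C=C(d)$.
\end{theorem}

This answers a question of David and Semmes \cite[p.~29]{DSbook} in all dimensions. The planar case was settled in \cite{Dab24}.

\begin{cor}\label{cor:DS}
Let $E\subset\R^d$ be a closed Ahlfors $m$-regular set. Suppose that
\[
\int_{\bG}\Hm\bigl(\pi_\theta(E\cap B(x,r))\bigr)\,d\sigma(\theta)\ge\delta r^m
\]
for all $x\in E$ and $0<r<\diam(E)$. Then $E$ has big pieces of Lipschitz graphs: for each such $x$ and $r$ there is an $L$-Lipschitz graph $\Gamma$ with $\Hm(E\cap B(x,r)\cap\Gamma)\ge r^m/L$, where $L$ depends only on $d$, $\delta$ and the regularity constant.
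\end{cor}

\begin{proof}
Between $E\cap B(x,r/3)$ and $E\cap B(x,r)$ there is a compact $m$-regular set whose regularity constant is controlled by that of $E$; see \cite[Lemma 2.2]{BHH}. Apply Theorem~\ref{thm:high} to this set.
\end{proof}

\subsubsection*{Related work}
Big pieces of Lipschitz graphs were obtained from projections by David and Semmes \cite{DS} under an additional flatness condition, and by Martikainen and Orponen \cite{MO} under $L^2$ bounds on projected measures. Orponen \cite{Orp} obtained them from big projections in a whole ball of directions at every location and scale, which is a special case of Corollary~\ref{cor:DS}. The paper \cite{Dab22} treats $L^\infty$ bounds in a measurable set of directions. Tao \cite{Tao} quantified Besicovitch's theorem in a different way. For applications of Theorem~\ref{thm:main} to analytic capacity and to the decay of Favard length, see \cite{Dab24} and the survey \cite{Tol}.

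Our argument owes a good deal to \cite{Dab24}, which contains the only earlier proof we know. From there we take the choice of good points and directions by a maximal function (Lemma~\ref{lem:G}), the plan of widening a good cone, and the separate treatment of its interior and its exterior. Lemma~\ref{lem:key} is a variant of the key geometric lemma of \cite[Section 12]{Dab24} and \cite{Dab22}, and it rests on the same descent to a locally extremal point. Lemma~\ref{lem:thick} is a one-scale form of the dichotomy behind Besicovitch's ``points of radiation''; see \cite[Chapter 18]{Mat}, and compare \cite{Orp} and \cite[Lemma 3.15]{Dab24}. The reduction to counting bad scales comes from \cite{MO}. Lemma~\ref{lem:colour} replaces \cite[Proposition 1.12]{MO}, and its proof is a random version of the coding argument of Jones \cite{Jon}.

The new ingredients are the \emph{records} of Section~\ref{sec:rad}, the way gaps are charged to them in Section~\ref{sec:ext}, and the pigeonhole argument of Section~\ref{sec:proof}. They take the place of the conical energies, the Fourier estimate, the approximation by segments, the anisotropic lattices, the stopping time trees and the iteration in \cite{Dab24}.

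\section{Outline of the proof}

\subsection{Radiation sets}
To a point $p\in E$ and a scale $2^{-k}$ we attach a set of directions $R_k(p)$. A direction belongs to it if the corresponding line through $p$ meets $E$ at distance about $2^{-k}$ from $p$, or if some tube around this line is heavy there. Lower regularity makes these sets thick: if a cone at $p$ meets $E$ at scale $2^{-k}$, then $R_k(p)$ fills a fixed proportion of a comparable arc of directions.

Given $n$, keep each direction only in the first $6n$ sets $R_k(p)$ that contain it. The trimmed sets have total measure at most $6n$. We call $(p,\theta)$ a record at scale $k$ if the $k$-th trimmed set fills that same proportion of an arc around $\theta$. By the weak type inequality, an average pair is a record at only $O_{A,\kappa}(n)$ scales.

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}
Consider pairs $(x,\theta)$ for which no tube around the line through $x$ orthogonal to $\theta$ is heavy. Let $N(h)$ count the scales at which the cone of aperture $h$ around this line meets $E$. It is enough to bound $N(h_0)$ for most such pairs, where $h_0\sim\kappa/A$. If we ignore the scales below an arbitrary threshold, then $N(h)$ is bounded for tiny $h$. We open the cone until $N$ is about to exceed $n$, and we make two observations.

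\begin{enumerate}[label=(\alph*)]
\item \emph{Opening the cone by a further constant factor rarely makes $N$ much larger than $n$.} Each new scale gives an interval of parallel lines that narrowly miss a piece of $E$. If one line has two such near misses, then one piece is seen from the other in a very narrow cone, and this creates records. Since records are few, so are the new scales.
\item \emph{If $N$ exceeds $n$, but not by much, then many nearby directions lie in roughly $n$ of the sets $R_k(x)$.} For very different values of $n$ these are disjoint events. So for some $n$ of controlled size the event is rare.
\end{enumerate}
For that $n$, most cones open all the way to $h_0$ while $N$ stays at most $n$.

\section{Preliminaries}

\subsection{Notation}
The symbols $\lesssim$, $\gtrsim$ and $\sim$ hide absolute constants. Balls $B(x,r)$ are open, and $|U|$ is the Lebesgue measure of $U\subset\R$. We use the arcs, tubes and cones
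\begin{align*}
J(\theta,h)&=\{\xi\in\bS:|\xi-\theta|\le h\},\\
T(x,\theta,w)&=\{y:|\pi_\theta(y-x)|<w\},\\
X(x,\theta,h)&=\{y:|\pi_\theta(y-x)|\le h|y-x|\}.
\end{align*}
Thus the axis of a tube or cone is \emph{orthogonal} to $\theta$. We write $\cM$ for the centred maximal operator, both on $\R$ and on $(\bS,\sigma)$. The \emph{weak type inequality} says that, for a finite measure $\nu$, the set $\{\cM\nu\ge t\}$ has measure $\lesssim\|\nu\|/t$.

From now on $E$ is as in Theorem~\ref{thm:main}, rescaled so that $\diam(E)=1$. Put $\mu=\HH|_E$ and $\lambda=\mu\times\sigma$, and note that $\mu(E)\ge1/A$. The parameters of the proof are
\begin{equation}\label{eq:param}
M=\frac{C_0}{\kappa},\qquad K\in[256AM,512AM)\ \text{a power of }2,\qquad
\alpha=2^{11},\qquad h_0=\frac{2^{-12}}{K}.
\end{equation}
Here $C_0\ge1$ is a large absolute constant, fixed in Section~\ref{sec:main}. No implicit constant depends on $C_0$ before that point. All sets and functions that we integrate are Borel, for routine reasons.

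\subsection{From big projections to light tubes}
Define the set of \emph{light pairs}
\[
G=\{(x,\theta)\in E\times\bS:\mu(T(x,\theta,w))\le Mw\text{ for all }w>0\},
\]
and let $G_\theta=\{x:(x,\theta)\in G\}$.

\begin{lemma}\label{lem:G}
If $C_0$ is large enough, then $\lambda(G)\ge\kappa\mu(E)/2$.
\end{lemma}

\begin{proof}
On $\pi_\theta(E)\setminus\pi_\theta(G_\theta)$ the maximal function of the push-forward $\pi_\theta\mu$ exceeds $M/2$. So this set has measure $\lesssim\mu(E)/M$, which is at most $\kappa\mu(E)/2$ for large $C_0$. Hence $\mu(G_\theta)\ge|\pi_\theta(G_\theta)|\ge|\pi_\theta(E)|-\kappa\mu(E)/2$. Integrate in $\theta$.
\end{proof}

\begin{lemma}\label{lem:few}
Let $(x,\theta)\in G$ and $0<w<1$. If $Z\subset E$ is $2w$-separated and $|\pi_\theta(z-x)|\le w$ for all $z\in Z$, then $\#Z\le2AM$.
\end{lemma}

\begin{proof}
The balls $B(z,w)$, $z\in Z$, are disjoint. Each has mass at least $w/A$, and all lie in $T(x,\theta,2w)$, which has mass at most $2Mw$.
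\end{proof}

\subsection{Bad scales}
An integer $k\ge0$ is a \emph{scale of the pair} $x,y$ if $2^{-k-1}\le|x-y|\le2^{-k}$. Any two distinct points of $E$ have one or two scales. Set
\[
\Bad(x,\theta,h)=\{k\ge0: k\text{ is a scale of }x,y\text{ for some }y\in E\cap X(x,\theta,h)\}.
\]

\begin{lemma}\label{lem:colour}
Let $F\subset E$ be Borel, and suppose that $\#\Bad(x,\theta,h)\le n$ for all $x\in F$. Then $\mu(F\cap\Gamma)\ge36^{-n}\mu(F)$ for some Lipschitz graph $\Gamma$ with $\lip(\Gamma)\le1/h$.
\end{lemma}

\begin{proof}
For each $k\ge0$, colour the half-open dyadic squares of side $2^{-k-2}$ with $36$ colours, according to their position modulo $6$ in each coordinate. This gives every point a $k$-colour. Two points with the same $k$-colour are at distance less than $2^{-k-1}$ or more than $2^{-k}$.

Choose colours $c_0,c_1,\dots$ independently and uniformly. Let $F'$ consist of the points $x\in F$ whose $k$-colour is $c_k$ for every $k\in\Bad(x,\theta,h)$. Each $x\in F$ lies in $F'$ with probability at least $36^{-n}$, so some choice gives $\mu(F')\ge36^{-n}\mu(F)$.

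Suppose that $x,y\in F'$ are distinct and $y\in X(x,\theta,h)$. Then also $x\in X(y,\theta,h)$, so a scale $k$ of this pair is bad for both points. Both then have $k$-colour $c_k$, which is impossible. Therefore $|\pi_\theta(x-y)|>h|x-y|$ for all distinct $x,y\in F'$. So $F'$ is the graph of a $(1/h)$-Lipschitz function on a subset of the line spanned by $\theta$. Extend this function to the whole line.
\end{proof}

\section{Main proposition}\label{sec:main}

Most light pairs have few bad scales, even for the fixed aperture $h_0$.

\begin{prop}\label{prop:main}
We have
\[
\lambda\bigl(\{(x,\theta)\in G:\#\Bad(x,\theta,h_0)>K^{6K^2}\}\bigr)\lesssim\frac{\mu(E)}{K}.
\]
\end{prop}

The proof is given in Sections~\ref{sec:rad}--\ref{sec:key}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $1/K\le\kappa/C_0$, we can fix $C_0$ so that Lemma~\ref{lem:G} applies and the set in Proposition~\ref{prop:main} has measure at most $\kappa\mu(E)/4$. By Fubini's theorem there is a direction $\theta$ for which
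\[
F=\{x\in E:\#\Bad(x,\theta,h_0)\le K^{6K^2}\}
\]
has $\mu(F)\ge\kappa\mu(E)/4$. Lemma~\ref{lem:colour} gives a graph $\Gamma$ with $\lip(\Gamma)\le2^{12}K$ and
\[
\mu(\Gamma)\ge\tfrac14\kappa\,36^{-K^{6K^2}}\mu(E).
\]
As $K\sim A/\kappa$, these are the required bounds.
\end{proof}

\section{Radiation sets}\label{sec:rad}

\begin{definition}
For $p\in E$ and $k\ge0$ let $\cA_k(p)=\{y\in E:2^{-k-2}\le|y-p|\le2^{-k+1}\}$. The \emph{radiation set} $R_k(p)$ consists of the directions $\xi\in\bS$ with at least one of the following properties:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\pi_\xi(y-p)=0$ for some $y\in\cA_k(p)$;
\item\label{R2} $\mu(\cA_k(p)\cap T(p,\xi,w))>2Mw$ for some $w>0$.
\end{enumerate}
\end{definition}

\subsection{Radiation sets and cones}
The next two lemmas are rough converses of each other. The first says that a point of $E$ in a cone produces many radiation directions.

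\begin{lemma}\label{lem:thick}
Let $p\in E$, $\theta\in\bS$, $r=2^{-k}$ and $0<h\le1/100$. Suppose that some $y\in E$ satisfies $r/3\le|y-p|\le3r/2$ and $|\pi_\theta(y-p)|\le hr$. Then, with $J=J(\theta,16h)$,
\[
\sigma(R_k(p)\cap J)\ge\sigma(J)/K.
\]
\end{lemma}

\begin{proof}
Let $B=E\cap B(y,hr)$. Then $B\subset\cA_k(p)$ and $\mu(B)\ge hr/A$. For $z\in B$ let $\xi(z)$ be the unit vector orthogonal to $z-p$ that is closest to $\theta$. Since $|\pi_\theta(z-p)|\le2hr\le8h|z-p|$, we have $\xi(z)\in J$. Also $\xi(z)\in R_k(p)$, by \ref{R1}.

Let $U$ be a relatively open subset of $J$ containing $R_k(p)\cap J$. By outer regularity it suffices to show that $\sigma(U)\ge\sigma(J)/K$, and we may assume that $U\ne J$. Then each component $I$ of $U$ has an endpoint $\xi\in J\setminus U$, and $\xi\notin R_k(p)$. If $\xi(z)\in I$, then
\[
|\pi_\xi(z-p)|\le|\xi-\xi(z)|\,|z-p|<20r\sigma(I).
\]
As \ref{R2} fails for $\xi$, these points $z$ have total mass at most $40Mr\sigma(I)$. Summing over the components gives $hr/A\le40Mr\sigma(U)$. Since $\sigma(J)\le6h$, we get $\sigma(U)\ge\sigma(J)/(240AM)$.
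\end{proof}

The second says that an empty cone at a light pair rules out radiation, also at nearby points.

\begin{lemma}\label{lem:stable}
Let $(x,\theta)\in G$, $0<h\le1$ and $r=2^{-k}$. Let $p\in E$ satisfy $|p-x|\le r/8$ and $|\pi_\theta(p-x)|\le hr/32$. If $R_k(p)$ meets $J(\theta,h/64)$, then $|i-k|\le2$ for some $i\in\Bad(x,\theta,h)$.
\end{lemma}

\begin{proof}
Suppose that there is no such $i$, and let $\xi\in J(\theta,h/64)$. Every $y\in\cA_k(p)$ satisfies $r/8\le|y-x|\le4r$, so the pair $x,y$ has a scale within distance $2$ of $k$. Hence $y\notin X(x,\theta,h)$, and so $|\pi_\theta(y-x)|>hr/8$. On the other hand,
\[
|\pi_\xi(y-p)-\pi_\theta(y-x)|\le|\xi-\theta|\,|y-p|+|\pi_\theta(p-x)|\le hr/16.
\]
It follows that $|\pi_\xi(y-p)|>\frac12|\pi_\theta(y-x)|$ for all $y\in\cA_k(p)$. This excludes \ref{R1}. It also gives $\cA_k(p)\cap T(p,\xi,w)\subset T(x,\theta,2w)$ for every $w$, which excludes \ref{R2} because $(x,\theta)\in G$. Thus $\xi\notin R_k(p)$.
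\end{proof}

\subsection{Records}
Fix an integer $n\ge1$. Let $R'_k(p)$ be the set of $\xi\in R_k(p)$ that lie in at most $6n$ of the sets $R_0(p),\dots,R_k(p)$. The set of \emph{records at scale $k$} is
\[
\Rec_k=\{(p,\theta)\in E\times\bS:\cM(\one_{R'_k(p)})(\theta)\ge1/K\}.
\]

\begin{lemma}\label{lem:rec}
We have $\sum_{k\ge0}\lambda(\Rec_k)\lesssim Kn\,\mu(E)$.
\end{lemma}

\begin{proof}
For fixed $p$, each direction lies in at most $6n$ of the sets $R'_k(p)$. Therefore $\sum_k\sigma(R'_k(p))\le6n$. Apply the weak type inequality to each $\one_{R'_k(p)}$, sum in $k$, and integrate in $p$.
\end{proof}

\section{Proof of the main proposition}\label{sec:proof}

Fix an integer $k_0\ge0$ and put
\[
N(x,\theta,h)=\#\bigl(\Bad(x,\theta,h)\cap[0,k_0]\bigr).
\]
By monotone convergence, it is enough to prove Proposition~\ref{prop:main} with $N$ in place of $\#\Bad$ and with a constant independent of $k_0$.

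If $(x,\theta)\in G$, then $N(x,\theta,h)\le K$ for all small $h$. Indeed, Lemma~\ref{lem:few} with $w\to0$ shows that the line $X(x,\theta,0)$ contains at most $2AM$ points of $E$. These account for at most $4AM\le K$ scales. For every other $k\le k_0$, the compact set $\{y\in E:2^{-k-1}\le|y-x|\le2^{-k}\}$ misses this line, so it misses $X(x,\theta,h)$ when $h$ is small.

For $(x,\theta)\in G$ and an integer $n\ge K$ we may therefore define
\[
h_n(x,\theta)=\max\bigl\{h\in\{h_0,h_0/2,h_0/4,\dots\}:N(x,\theta,h)\le n\bigr\}.
\]
Widening this cone by the factor $\alpha$ costs little on average.

\begin{prop}\label{prop:widen}
For every integer $n\ge K$,
\[
\int_GN\bigl(x,\theta,\alpha h_n(x,\theta)\bigr)\,d\lambda(x,\theta)\lesssim K^3n\,\mu(E).
\]
\end{prop}

We postpone the proof to Section~\ref{sec:ext}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $N^*(x,\xi)=\#\{0\le k\le k_0:\xi\in R_k(x)\}$, and consider the sets
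\[
W_n=\Bigl\{(x,\xi)\in E\times\bS:\frac{n}{2K}\le N^*(x,\xi)\le6K^4n\Bigr\},\qquad n=K^{6i},\quad i=1,\dots,K^2.
\]
They are pairwise disjoint, so we can fix one of these $n$ with $\lambda(W_n)\le\mu(E)/K^2$. By Proposition~\ref{prop:widen} and Chebyshev's inequality, the pairs in $G$ with $N(x,\theta,\alpha h_n(x,\theta))>K^4n$ have measure $\lesssim\mu(E)/K$. It remains to prove the same bound for the set $G'$ of pairs $(x,\theta)\in G$ with
\[
N(x,\theta,h_0)>n\qquad\text{and}\qquad N(x,\theta,\alpha h_n(x,\theta))\le K^4n.
\]

Let $(x,\theta)\in G'$, $h=h_n(x,\theta)$ and $J=J(\theta,32h)=J(\theta,\alpha h/64)$. Lemma~\ref{lem:stable}, with $p=x$ and aperture $\alpha h$, shows that
\[
N^*(x,\xi)\le5N(x,\theta,\alpha h)+2\le6K^4n\qquad\text{for all }\xi\in J.
\]
(The term $2$ accounts for bad scales just beyond $k_0$.)

Next, $h<h_0$, so by maximality $S=\Bad(x,\theta,2h)\cap[0,k_0]$ has more than $n$ elements. By Lemma~\ref{lem:thick}, the function $g=\sum_{k\in S}\one_{R_k(x)}$ has mean at least $\#S/K$ on $J$. Since $g\le\#S$, it follows that $g\ge\#S/(2K)$ on a proportion at least $1/(2K)$ of $J$. On this part of $J$ we have $N^*(x,\xi)\ge g(\xi)\ge n/(2K)$, and hence $(x,\xi)\in W_n$.

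We have shown that $\cM(\one_{W_n}(x,\cdot))(\theta)\ge1/(2K)$ for all $(x,\theta)\in G'$. The weak type inequality, applied for each $x$, gives $\lambda(G')\lesssim K\lambda(W_n)\le\mu(E)/K$.
\end{proof}

\section{Exterior scales pack}\label{sec:ext}

Here we prove Proposition~\ref{prop:widen}. Fix $n\ge K$, and define the records with this $n$. Until the last step we also fix $\theta$, and we write $\pi=\pi_\theta$ and $h(x)=h_n(x,\theta)$.

A scale $k\le k_0$ is \emph{exterior} for $x\in G_\theta$ if $k\in\Bad(x,\theta,\alpha h(x))$ while none of $k-1,k,k+1$ lies in $\Bad(x,\theta,h(x))$. Let $e(x)$ be the number of exterior scales. Since $N(x,\theta,h(x))\le n$,
\begin{equation}\label{eq:ext}
N(x,\theta,\alpha h(x))\le3n+1+e(x).
\end{equation}

\subsection{From exterior scales to gaps}
Each exterior scale gives an interval of lines $\pi^{-1}(s)$ that narrowly miss a piece of $E$. The following lemma is proved in Section~\ref{sec:key}.

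\begin{lemma}\label{lem:key}
Let $k$ be exterior for $x\in G_\theta$, and put $h=h(x)$, $r=2^{-k}$ and $u=h_0hr$. Then there are a point $z\in E$ and an open interval $H$ of length $u$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{i} $|z-x|\le2r$ and $|\pi(z-x)|\le\alpha hr$;
\item\label{ii} $|s-\pi(z)|<2u$ for all $s\in H$;
\item\label{iii} $|s-\pi(y)|\ge u$ for all $s\in H$ and all $y\in E$ with $|y-z|\le r/K$.
\end{enumerate}
\end{lemma}

We call $u$ the \emph{width} of the exterior scale. It is a power of $2$, and for fixed $x$ it determines $k$. So we may denote the point and the interval by $z(x,u)$ and $H(x,u)$. Let $F_u$ be the set of $x\in G_\theta$ having an exterior scale of width $u$, and let $H_u$ be the open set $\bigcup_{x\in F_u}H(x,u)$.

\begin{lemma}\label{lem:gaps}
All the sets $H_u$ lie in one interval of length $3$, and
\[
\int_{G_\theta}e(x)\,d\mu(x)\lesssim KM\sum_u|H_u|.
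\]
\end{lemma}

\begin{proof}
Put $D=2\alpha/h_0\sim K$. By \ref{i} and \ref{ii}, every $s\in H(x,u)$ satisfies
\[
|s-\pi(x)|<\alpha hr+2u\le Du=2\alpha hr\le1.
\]
This proves the first claim. Now choose a maximal family $x_1,\dots,x_l\in F_u$ whose projections are $2Du$-separated. The intervals $H(x_i,u)$ are disjoint, so $|H_u|\ge lu$. The tubes $T(x_i,\theta,2Du)$ cover $F_u$, and $(x_i,\theta)\in G$, so $\mu(F_u)\le2DMlu\lesssim KM|H_u|$. Finally, $e=\sum_u\one_{F_u}$.
\end{proof}

\subsection{From gaps to records}
We have to control the overlap of the sets $H_u$. The point is that two gaps on the same line create a ball of records.

\begin{lemma}\label{lem:two}
Let $s\in H(x,u)\cap H(x',u')$ with $u'<u$, and put $z=z(x,u)$ and $z'=z(x',u')$. Then $z\ne z'$. If $j$ is a scale of the pair $z,z'$, then there is $0<t\le2^{-j-2}$ such that
\[
|s-\pi(z)|<2t\qquad\text{and}\qquad(p,\theta)\in\Rec_j\quad\text{for all }p\in E\cap B(z,t).
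\]
\end{lemma}

\begin{proof}
Let $h=h(x)$, and let $r=2^{-k}$ be such that $u=h_0hr$. By \ref{ii} we have $|s-\pi(z')|<2u'\le u$. So \ref{iii}, applied to $H(x,u)$, gives $|z-z'|>r/K$. Put $\rho=2^{-j}$ and $t=2^{-12}h\rho$. Then $r<K\rho$, and hence $u<t$. In particular $|s-\pi(z)|<2t$ and $|\pi(z'-z)|<3t$.

Let $p\in E\cap B(z,t)$. Then $\rho/3\le|z'-p|\le3\rho/2$ and $|\pi(z'-p)|\le4t=2^{-10}h\rho$. Lemma~\ref{lem:thick} gives
\[
\sigma(R_j(p)\cap J)\ge\sigma(J)/K,\qquad\text{where }J=J(\theta,h/64).
\]
It remains to show that at most $6n$ of the sets $R_0(p),\dots,R_j(p)$ meet $J$. For then $R_j(p)\cap J\subset R'_j(p)$, and so $(p,\theta)\in\Rec_j$.

By \ref{i} and $r<K\rho$,
\[
|p-x|\le t+2r\le3K\rho,\qquad|\pi(p-x)|\le t+\alpha hr\le2^{12}Kh\rho.
\]
So Lemma~\ref{lem:stable} applies to $x$, $p$ and $h$ at every scale $i$ with $2^{-i}\ge2^{17}K\rho$. Such $i$ satisfy $i+2\le k\le k_0$. As $N(x,\theta,h)\le n$, at most $5n$ of the corresponding sets $R_i(p)$ meet $J$. The remaining indices $i\le j$ number at most $17+\log_2K\le n$.
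\end{proof}

For $j\ge0$ and a half-open dyadic square $Q$ of side $2^{-j-2}$, let $\nu_Q$ be the push-forward under $\pi$ of the restriction of $\mu$ to $\{p\in3Q:(p,\theta)\in\Rec_j\}$. Put
\[
L_Q=\{s\in\R:\cM\nu_Q(s)\ge1/(6A)\}.
\]

\begin{lemma}\label{lem:overlap}
For every $s\in\R$ we have $\sum_u\one_{H_u}(s)\le1+\sum_Q\one_{L_Q}(s)$.
\end{lemma}

\begin{proof}
Take finitely many distinct widths $u$ with $s\in H_u$. For each of them choose $x_u\in F_u$ with $s\in H(x_u,u)$, and put $z_u=z(x_u,u)$. These points are distinct by Lemma~\ref{lem:two}. We delete them one at a time until a single point is left, as follows. Take a closest pair among the remaining points, and let $j$ be a scale of this pair. Delete the member $z$ of the pair that has the larger width, and mark the dyadic square $Q\ni z$ of side $2^{-j-2}$.

Let $t$ be given by Lemma~\ref{lem:two}. The ball $B(z,t)$ lies in $3Q$, has mass at least $t/A$, and projects into $(s-3t,s+3t)$. All its points in $E$ are records at scale $j$. Hence $s\in L_Q$.

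When $z$ is deleted, every other remaining point is at distance at least $2^{-j-1}>\diam(Q)$ from $z$. None of them lies in $Q$, so $Q$ is never marked again. Thus the number of deleted points is at most $\sum_Q\one_{L_Q}(s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:widen}]
The weak type inequality gives $|L_Q|\lesssim A\|\nu_Q\|$, and the squares $3Q$ of a given size have bounded overlap. We integrate Lemma~\ref{lem:overlap} over the interval of length $3$ from Lemma~\ref{lem:gaps} and obtain
\[
\sum_u|H_u|\le3+\sum_Q|L_Q|\lesssim1+A\sum_{j\ge0}\mu(\{p:(p,\theta)\in\Rec_j\}).
\]
Combine this with \eqref{eq:ext} and Lemma~\ref{lem:gaps}, and integrate in $\theta$. By Lemma~\ref{lem:rec},
\[
\int_GN(x,\theta,\alpha h_n(x,\theta))\,d\lambda\lesssim n\,\mu(E)+KM\bigl(1+AKn\,\mu(E)\bigr).
\]
Since $1\le A\mu(E)$ and $AM\le K$, the right-hand side is $\lesssim K^3n\,\mu(E)$.
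\end{proof}

\section{Key geometric lemma}\label{sec:key}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Put $f(y)=|\pi(y-x)|$ and $w=\alpha hr$. Since $h\le h_0$, we have $2w\le r/K$. Since $k\in\Bad(x,\theta,\alpha h)$, there is $z_0\in E$ with $r/2\le|z_0-x|\le r$ and $f(z_0)\le w$.

Suppose that $z_i$ has been chosen. If it minimizes $f$ on the compact set $\{y\in E:|y-z_i|\le r/K\}$, we stop. Otherwise we let $z_{i+1}$ be a minimizer of $f$ on this set. The values $f(z_i)$ decrease strictly. For $j\ge i+2$ we have $f(z_j)<f(z_{i+1})$, and hence $|z_j-z_i|>r/K\ge2w$. So Lemma~\ref{lem:few} applies to $z_0,z_2,z_4,\dots$, and the process stops after at most $4AM\le K/4$ steps. Its last point $z$ satisfies $|z-z_0|\le r/4$, $f(z)\le w$, and
\begin{equation}\label{eq:min}
f(y)\ge f(z)\qquad\text{for all }y\in E\text{ with }|y-z|\le r/K.
\end{equation}

In particular $r/4\le|z-x|\le2r$, and \ref{i} holds. The pair $x,z$ has one of the scales $k-1,k,k+1$, none of which lies in $\Bad(x,\theta,h)$. Therefore $f(z)>h|z-x|\ge hr/4\ge2u$.

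Let $s_0$ be the point on the segment from $\pi(z)$ to $\pi(x)$ at distance $3u/2$ from $\pi(z)$, and put $H=\{s:|s-s_0|<u/2\}$. Then \ref{ii} is clear. If $s\in H$ and $y$ is as in \eqref{eq:min}, then
\[
|s-\pi(y)|\ge f(y)-|\pi(x)-s_0|-|s_0-s|\ge f(z)-\bigl(f(z)-\tfrac32u\bigr)-\tfrac12u=u.
\]
This is \ref{iii}.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\appendix

\section{Higher dimensions}\label{app:high}

We prove Theorem~\ref{thm:high}. Implicit constants may now depend on $d$. We take $\mu=\Hm|_E$, where $\Hm$ is normalized to agree with Lebesgue measure on $m$-planes. We replace $\bS$ by $\bG$, with the metric $|\xi-\theta|=\|\pi_\xi-\pi_\theta\|$, and we replace the target $\R$ of $\pi_\theta$ by the plane $\theta$. The bound $Mw$ in the definition of $G$ becomes $Mw^m$, and the bound $2Mw$ in \ref{R2} becomes $2^mMw^m$. In \eqref{eq:param} we replace $256$ and $512$ by $C_1$ and $2C_1$, where $C_1=C_1(d)$ is large. The other definitions in Sections 3--\ref{sec:proof} are kept, except as listed in Section~\ref{subsec:rest}.

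\subsection{Radiation sets in the Grassmannian}
Let $q=m(d-m)$. Then $\sigma(J(\xi,t))\sim t^q$ for $0<t\le1$, so the weak type inequality holds on $\bG$. For $v\ne0$, the set $\Sigma_v=\{\xi:\pi_\xi(v)=0\}$ is the Grassmannian of $m$-planes in $v^\perp$, of dimension $q-m$. Its invariant probability measure $\sigma_v$ satisfies
\begin{equation}\label{eq:sub}
\sigma_v(J(\xi,t))\sim t^{q-m}\qquad\text{for }\xi\in\Sigma_v,\ 0<t\le1.
\end{equation}
Moreover, if $|\pi_\theta(v)|<|v|$, then
\begin{equation}\label{eq:rot}
\dist(\theta,\Sigma_v)\le|\pi_\theta(v)|/|v|.
\end{equation}
Indeed, if $\pi_\theta(v)\ne0$, then $\theta$ is the orthogonal sum of the line spanned by $\pi_\theta(v)$ and a subspace orthogonal to $v$. Rotate this line, within the span of $v$ and $\pi_\theta(v)$, until it is orthogonal to $v$. The sine of the angle of rotation is $|\pi_\theta(v)|/|v|$.

\begin{proof}[Proof of Lemma~\ref{lem:thick} in $\bG$]
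Again $B=E\cap B(y,hr)$ lies in $\cA_k(p)$, and $\mu(B)\ge(hr)^m/A$. For $z\in B$ we have $|\pi_\theta(z-p)|\le8h|z-p|$. Put $J'=J(\theta,9h)$. By \eqref{eq:sub} and \eqref{eq:rot}, $\sigma_{z-p}(J')\gtrsim h^{q-m}$. Also $\Sigma_{z-p}\subset R_k(p)$, by \ref{R1}.

Let $U\subset\bG$ be an open set containing $R_k(p)\cap J$. It suffices to show that $\sigma(U)\gtrsim h^q/(AM)$, since we can then take $C_1$ large. This bound is clear if some point of $J'$ is at distance at least $h$ from $\bG\setminus U$. Otherwise, the $5r$-covering lemma gives points $\xi_i\in U\cap J'$, with $t_i=\dist(\xi_i,\bG\setminus U)<h$, such that the open balls with centres $\xi_i$ and radii $t_i$ are disjoint and the balls $J_i=J(\xi_i,5t_i)$ cover $U\cap J'$. In particular $\sum_it_i^q\lesssim\sigma(U)$.

Choose $\xi_i'\notin U$ with $|\xi_i'-\xi_i|=t_i$. Then $\xi_i'\in J$, so $\xi_i'\notin R_k(p)$. If $z\in B$ and $\Sigma_{z-p}$ meets $J_i$, then $|\pi_{\xi_i'}(z-p)|\le12t_ir$. As \ref{R2} fails for $\xi_i'$, these points $z$ have mass $\lesssim M(t_ir)^m$. For each of them $\sigma_{z-p}(J_i)\lesssim t_i^{q-m}$, by \eqref{eq:sub}. Since $\Sigma_{z-p}\cap J'\subset U\cap J'$ for all $z\in B$, we conclude that
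\[
\frac{h^qr^m}{A}\lesssim\int_B\sigma_{z-p}(J')\,d\mu(z)\le\sum_i\int_B\sigma_{z-p}(J_i)\,d\mu(z)\lesssim Mr^m\sum_it_i^q\lesssim Mr^m\sigma(U).\qedhere
\]
\end{proof}

\subsection{The remaining steps}\label{subsec:rest}
The proofs of Lemmas~\ref{lem:G}, \ref{lem:stable}, \ref{lem:rec} and \ref{lem:two} carry over as they stand. The other steps need only the following changes of constants. Fix an integer $a$ with $2^{a-1}>\sqrt d$.

\begin{enumerate}[label=(\arabic*)]
\item The bound in Lemma~\ref{lem:few} becomes $2^mAM$. Its two uses, in Sections~\ref{sec:proof} and~\ref{sec:key}, require only that $2^{m+1}AM\le K/4$, which holds for large $C_1$.
\item In Lemma~\ref{lem:colour} we colour dyadic cubes of side $2^{-k-a}$ by their position modulo $2^a+2$. Thus $36$ becomes $(2^a+2)^d$. The function is extended by Kirszbraun's theorem.
\item In Lemma~\ref{lem:key} the same formula defines $H$ as a ball of diameter $u$ in $\theta$, so $|H|\sim u^m$. In Lemma~\ref{lem:gaps} the sets $H_u$ lie in a ball of radius $2$, and $\mu(F_u)\le lM(2Du)^m\lesssim K^mM|H_u|$.
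\item In Lemma~\ref{lem:overlap} we use cubes $Q$ of side $2^{-j-a}$, and $L_Q=\{\cM\nu_Q\ge c/A\}$ with $c=c(d)$ small. The radius from Lemma~\ref{lem:two} satisfies $t\le2^{-j}/K\le2^{-j-a}$, so again $B(z,t)\subset3Q$.
\item Proposition~\ref{prop:widen} now holds with $K^{m+2}$ in place of $K^3$. In the proof of Proposition~\ref{prop:main} we therefore replace $K^4$ by $K^{m+3}$ and $K^{6i}$ by $K^{(m+5)i}$.
\end{enumerate}
So Proposition~\ref{prop:main} holds with the threshold $K^{(m+5)K^2}$, and the argument of Section~\ref{sec:main}, with $C_0=C_0(d)$, gives Theorem~\ref{thm:high}. \qed

\end{document}
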